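\documentclass{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathbf T}
\newcommand{\n}{\mathbf n}
\newcommand{\p}{\partial}

\begin{document}

\title{The exact logarithmic threshold for quasilinear wave equations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

\emph{Ohlmann showed that $\Box u=(Du)D^2u$ is ill-posed in $H^{11/4}(\ln H)^{-\beta}\times H^{7/4}(\ln H)^{-\beta}$ for $\beta>1/2$. We settle every value of $\beta$: the problem is ill-posed for $\beta\ge-1/2$ and well-posed for $\beta<-1/2$. More generally, scalar quasilinear wave equations in two dimensions are well-posed in $B^{11/4}_{2,1}\times B^{7/4}_{2,1}$, which is an endpoint form of the theorem of Smith and Tataru. If the null condition fails, they are ill-posed in every logarithmic perturbation of $H^{11/4}\times H^{7/4}$ that does not embed in this space.}

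\section{Introduction}

We ask how rough the initial condition may be in the Cauchy problem
\begin{equation}\label{QLW}
g^{ij}(U)\p_i\p_ju=F(U),\qquad U=(u,\p u),\qquad (u,\p_tu)_{|t=0}=(f,h),
\end{equation}
on $[0,T]\times\R^2$. The functions $g$ and $F$ of $(u,p)\in\R^4$ are smooth, $F(0)=0$, $g^{00}=1$, and the matrix $\bar g^{ab}=g^{0a}g^{0b}-g^{ab}$ ($a,b=1,2$) is positive definite. A metric close to that of Minkowski takes this form after division by $g^{00}$. The main example, hyperbolic where $Du<1$, is
\begin{equation}\label{model}
\Box u=(Du)D^2u,\qquad \Box=\p_t^2-\Delta,\quad D=\p_{x_1}-\p_t .
\end{equation}

After the work of Bahouri and Chemin \cite{BC}, Tataru \cite{Ta}, Klainerman and Rodnianski \cite{KR1} and Geba \cite{Ge}, Smith and Tataru \cite{ST} proved that \eqref{QLW} is well-posed in $H^s\times H^{s-1}$ for $s>11/4$. The index is $7/4$ when $g$ depends on $u$ only. The strict inequality is still present in the recent results on the Euler equations \cite{Zh}. The index has been lowered under a null condition, for the minimal surface equation \cite{AIT}.

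In the other direction, Ohlmann \cite{O1} adapted the three-dimensional counterexample of Lindblad \cite{Li} to \eqref{model}. Let $H^s(\ln H)^{-\beta}$ have the norm $\|\langle\xi\rangle^s(\ln(e+|\xi|))^{-\beta}\hat f\|_{L^2}$. For $\beta>1/2$, he gave data in $H^{11/4}(\ln H)^{-\beta}\times H^{7/4}(\ln H)^{-\beta}$ for which there is no solution with values in $H^{11/4-\lambda}\times H^{7/4-\lambda}$, $\lambda$ small. Perturbed equations are treated in \cite{O2}. An, Chen and Yin \cite{ACY1} state that, for elastic waves and for $\Box u=\p_1(\p_1u)^2$, there are smooth data whose $\dot H^{11/4}\times\dot H^{7/4}$ norms and lifespans both tend to $0$ (see Remark \ref{rem}). For the Euler and MHD equations \cite{ACY2}, they obtain instantaneous shocks below the index $7/4$, and at that index in anisotropic spaces.

\begin{definition}
Let $\Omega$ be a disc or $\R^2$. A \emph{solution} on $[0,T]\times\Omega$ is a distributional solution with $(u,\p_tu)\in C([0,T];H^s(\Omega)\times H^{s-1}(\Omega))$ for some $s>2$. It is \emph{strong} if moreover $\p^2u\in L^1_tL^\infty_x$.
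\end{definition}

The index $2$ is the one given by scaling. For any solution, $U$ is continuous and $\p^2u\in L^\infty_tL^{2+\eta}_x$ for some $\eta>0$. Equation \eqref{model} is understood as solved for $\p_t^2u$.

\begin{theorem}\label{main}
Consider \eqref{model} with data in $H^{11/4}(\ln H)^{-\beta}\times H^{7/4}(\ln H)^{-\beta}$.
\begin{itemize}
\item[(i)] If $\beta\ge-1/2$, in particular if $\beta=0$, there are compactly supported data of arbitrarily small norm that have no solution on $[0,T]\times\R^2$ for any $T>0$.
\item[(ii)] If $\beta<-1/2$, the problem is locally well-posed, in the sense of Theorem \ref{pos}, for all data with $\sup(\p_1f-h)<1$.
\end{itemize}
\end{theorem}

Both parts hold in much greater generality. A \emph{weight} is a positive sequence $(w_k)_{k\ge0}$ with $w_{k+1}/w_k\to1$. For $1\le q<\infty$, and with $P_k$ the inhomogeneous Littlewood--Paley projections, set
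\[
\|f\|_{B^s_{w,q}}=\big\|(w_k2^{ks}\|P_kf\|_{L^2})_k\big\|_{\ell^q},\qquad \X_{w,q}=B^{11/4}_{w,q}\times B^{7/4}_{w,q}.
\]
The choice $w=1$, $q=1$ gives the Besov space $\X_*=B^{11/4}_{2,1}\times B^{7/4}_{2,1}$. We have $\X_{w,q}\subset\X_*$ exactly when $1/w\in\ell^{q'}$, where $1/q+1/q'=1$.

\begin{theorem}\label{pos}
Suppose that $1/w\in\ell^{q'}$. For every $M$ there is $T>0$ such that each $(f,h)\in\X_{w,q}$ with $\|(f,h)\|_{\X_*}\le M$ has a unique strong solution of \eqref{QLW} on $[0,T]\times\R^2$. It satisfies $\p^2u\in L^4_tL^\infty_x$, and $(f,h)\mapsto(u,\p_tu)$ is continuous from this set of data into $C([0,T];\X_{w,q})$.
\end{theorem}

We call \eqref{QLW} \emph{genuinely nonlinear} if the null condition fails at the origin, that is, if some covector $\xi$ satisfies
\begin{equation}\label{GN}
g^{ij}(0)\xi_i\xi_j=0,\qquad \p_{p_k}g^{ij}(0)\xi_i\xi_j\xi_k\ne0 .
\end{equation}
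We call it \emph{variational} if $F=0$ and $g^{ij}=\mathscr L_{p_ip_j}/\mathscr L_{p_0p_0}$ for a smooth $\mathscr L(p)$ with $\mathscr L_{p_0p_0}>0$.

\begin{theorem}\label{neg}
Suppose that $1/w\notin\ell^{q'}$ and that \eqref{QLW} is genuinely nonlinear. Let $B$ be a disc, and let $\X(B)$ be the closure of $C_c^\infty(B)^2$ in $\X_{w,q}$. The data that have a strong solution on $[0,T]\times B$ for some $T>0$ form a meagre subset of $\X(B)$. If the equation is variational, the same holds with ``solution'' in place of ``strong solution''.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorems \ref{pos} and \ref{neg}]
Take $q=2$ and $w_k=(1+k)^{-\beta}$. Then $1/w\in\ell^2$ if and only if $\beta<-1/2$. Given $0<v_0<1$, choose a smooth $\mathcal Z$ with $\mathcal Z''<1$ and $\mathcal Z''(v)=v$ for $v\le v_0$. The Lagrangian $\frac12(p_0^2-p_1^2-p_2^2)-\mathcal Z(p_1-p_0)$ gives a variational equation \eqref{QLW}, which satisfies \eqref{GN} with $\xi=(-1,1,0)$. It coincides with \eqref{model} as long as $Du\le v_0$. By continuity this is so for a short time whenever $\sup(\p_1f-h)<v_0$.
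\end{proof}

\begin{remark}\label{rem}
By Theorem \ref{pos}, data for a scalar equation whose lifespans tend to $0$ are unbounded in $\X_*$. If they are small in $H^{11/4}\times H^{7/4}$, they must therefore occupy more and more dyadic frequencies. The profile in the arXiv version of \cite{ACY1} lives at a single dyadic scale, and we do not rely on that paper. Its scalar statement follows from Lemma \ref{small} and Proposition \ref{nosol} below.
\end{remark}

\subsection*{Notations}

We write $\p$ for the space-time gradient, $\nabla$ for the spatial one, $\Box_g=g^{ij}\p_i\p_j$ and $\T=\p_t+g^{0a}\p_a$. Thus $g^{ij}=\T^i\T^j-\bar g^{ij}$, where $\bar g$ has only spatial components. Lengths and products of spatial vectors with respect to the inverse matrix $\bar g_{ab}$ are written $\bar g(\cdot,\cdot)$. The velocities of causal curves fill the ellipse
\[
E=\{(g^{01},g^{02})+N:\ \bar g(N,N)\le1\}.
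\]
We set $n(\omega)=(\cos\omega,\sin\omega)$, $e_1=(1,0)$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^2)}$.

\section{Strategy and lemmas on the logarithmic perturbations of $H^s$}

\subsection{Strategy}

Sections \ref{sdata}--\ref{sbaire} prove Theorem \ref{neg}. As in \cite{Li,O1}, we let a plane wave break inside a parabolic domain of dependence. Our data are a sum of bumps of size $2^{-k}\times2^{-k/2}$, all centred at the same point. Their amplitudes add up in $\ell^1$ in the rate of compression, but only in weighted $\ell^q$ in the norm. The analysis of the plane wave follows Lax \cite{La}, and the uniqueness argument for variational equations is the relative energy method of Dafermos \cite{Da}.

Sections \ref{scones}--\ref{swp} prove Theorem \ref{pos} by means of a Strichartz estimate with no loss, not even a logarithm. We use no wave packets. Instead, we integrate the equation over one exact light cone, in the spirit of the Kirchhoff--Sobolev formula of \cite{KR2}. The cones are controlled through the structure of the Ricci tensor found in \cite{KR1}, which suffices in two dimensions because there is no shear. The estimate then reduces to a bound on the overlap of two wave fronts. Related overlap bounds appear in \cite{ST,Sz}, and flat Strichartz estimates are derived from intersections of annuli in \cite{Sc}.

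\subsection{Products and commutators}

The next lemma is classical without weights \cite[Chapter 2]{BCD}.

\begin{lemma}\label{calc}
Let $s\ge3/4$, write $B^s=B^s_{w,q}$, and let $G$ be smooth. Then
\begin{align*}
\|G(V)-G(0)\|_{B^s}&\le C(\|V\|_\infty)\|V\|_{B^s},\\
\|ab\|_{B^s}&\lesssim\|a\|_\infty\|b\|_{B^s}+\min\big(\|b\|_\infty\|a\|_{B^s},\ \|b\|_2\|a\|_{B^{s+1}}\big),\\
\big\|(w_k2^{ks}\|[a,P_k]\nabla b\|_2)_k\big\|_{\ell^q}&\lesssim\|a\|_{W^{1,\infty}}\|b\|_{B^s}+\|b\|_\infty\|a\|_{B^{s+1}}.
\end{align*}
\end{lemma}

\begin{proof}
Write $b_l=P_lb$. Telescoping gives $G(V)-G(0)=\sum m_lV_l$ with $\|\nabla^Nm_l\|_\infty\lesssim2^{lN}$. Hence, for every $N$,
\[
\|P_k(G(V)-G(0))\|_2\lesssim\sum_l\min(1,2^{N(l-k)})\|V_l\|_2 .
\]
Splitting $b=b_{\ge k-5}+b_{<k-5}$, and in the commutator also $a=a_{<k-3}+a_{\ge k-3}$, we get
\begin{align*}
\|P_k(ab)\|_2&\lesssim\|a\|_\infty\sum_{l\ge k-5}\|b_l\|_2+\|b_{<k-5}\|_\infty\sum_{|l-k|\le5}\|a_l\|_2,\\
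\|[a,P_k]\nabla b\|_2&\lesssim\|a\|_{W^{1,\infty}}\sum_{l\ge k-5}\|b_l\|_2+\|b\|_\infty\sum_{|l-k|\le5}2^l\|a_l\|_2 .
\end{align*}
Moreover $\|b_{<k-5}\|_\infty\lesssim\min(\|b\|_\infty,2^k\|b\|_2)$. Since $w_k/w_l\lesssim2^{|k-l|/4}$, Young's inequality concludes the proof.
\end{proof}

\section{Construction and control of the initial condition}\label{sdata}

From here to the end of Section \ref{sbaire}, we work under the hypotheses of Theorem \ref{neg}. The constants $c,C$ depend only on the equation, unless they carry a star.

\subsection{Plane waves}

Put $c_\pm=g^{01}\pm\sqrt{\bar g^{11}}$. After a rotation of $\R^2$ and a rescaling of $\xi$, the covector in \eqref{GN} is $(-c_+(0),1,0)$. For functions of $(t,x_1)$, set $\p_\pm=\p_t+c_\pm\p_1$, $p_0=\p_tu$ and $p_1=\p_1u$. Then \eqref{QLW} reads $\p_\pm p_0+c_\mp\p_\pm p_1=F$.

Near the origin, choose smooth functions $R_\pm(u,p_0,p_1)$, vanishing at $0$, whose differentials in $(p_0,p_1)$ are nonzero multiples of $dp_0+c_\mp dp_1$. In the variational case we take them independent of $u$. Then $(u,R_+,R_-)$ are coordinates on a small cube, and
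\begin{equation}\label{riem}
\p_\pm R_\pm=G_\pm(u,R_+,R_-),
\end{equation}
with $G_\pm$ smooth. In the variational case $G_\pm=0$.

Differentiate $c_+^2-2g^{01}c_++g^{11}=0$ with respect to $p$ in the direction $\xi$. By \eqref{GN}, the derivative of $c_+$ in this direction is nonzero at the origin. This direction keeps $u$ and $R_-$ fixed. Choosing the sign of $R_+$, we may therefore assume that
\begin{equation}\label{gamma}
\gamma:=\p c_+/\p R_+\ge c>0\quad\text{on the cube.}
\end{equation}
Define $\mathcal H$ near $0$ by $R_-(u,\mathcal H(u,p_1),p_1)=0$. The function $\mathcal R(u,p_1)=R_+(u,\mathcal H(u,p_1),p_1)$ has $\p_{p_1}\mathcal R(0)\ne0$.

\subsection{The data}

Since $1/w\notin\ell^{q'}$, there are $a_k\ge0$ with $(w_ka_k)\in\ell^q$ and $\sum a_k=\infty$. Decreasing them, we can also arrange that $a_k\le1$ and $a_k\to0$. Fix $\Phi\in C_c^\infty(-1,1)$ equal to $y^2/2$ for $|y|\le1/2$, and $\psi\in C_c^\infty(\R)$ equal to $1$ on $[-2,2]$. For $K<K'$ we set
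\begin{equation}\label{data}
f=\pm\sum_{k=K}^{K'}a_k2^{-2k}\Phi(2^kx_1)\psi(2^{k/2}x_2),\qquad h=\mathcal H(f,\p_1f),\qquad A=\sum_{k=K}^{K'}a_k ,
\end{equation}
where the sign is opposite to that of $\p_{p_1}\mathcal R(0)$. We take $K$ large, and then $K'$ so that $A$ is as large as we wish. These data are smooth and supported in $|x|\le C2^{-K/2}$, and $|f|+|\nabla f|+|h|\le C2^{-K}$.

\begin{lemma}\label{small}
We have $\|(f,h)\|_{\X_{w,q}}\lesssim\|(w_ka_k)_{k\ge K}\|_{\ell^q}$, which tends to $0$ as $K\to\infty$, uniformly in $K'$. Moreover $(f,h)(x)=(f,h)(x_1,0)$ on
\[
\Pi=\{x_1\ge0,\ |x_2|\le\sqrt{x_1}+2^{-K'/2}\}.
\]
\end{lemma}

\begin{proof}
The function $b_k=2^{-2k}\Phi(2^kx_1)\psi(2^{k/2}x_2)$ satisfies $\|b_k\|_{H^m}\lesssim2^{k(m-11/4)}$ for $m=0$ and $m=4$. Hence $2^{11l/4}\|P_lb_k\|_2\lesssim2^{-|l-k|}$, and Young's inequality bounds $f$. Lemma \ref{calc} then bounds $h$. If $x\in\Pi$ and $\Phi(2^kx_1)\ne0$, then $2^{k/2}|x_2|\le2$, so $\psi(2^{k/2}x_2)=1$.
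\end{proof}

\section{Blow-up of the plane wave and control of the blow-up time}

In this section we study the plane wave $\tilde u(t,x_1)$ with data $(f,h)(x_1,0)$, $x_1\ge0$. Let $\phi(t,y)$ be the integral curve of $\p_+$ starting from $y\ge0$, and put $z_\pm=\p_1R_\pm$.

By the classical theory of hyperbolic systems in one dimension \cite[Chapter IV]{Ho}, $\tilde u$ is smooth in a maximal region $\{0\le t<T,\ x_1\ge\phi(t,0)\}$. It can be continued as long as its state $\tilde U$ stays in a compact part of the cube and $z_\pm$ stay bounded. Backward characteristics of both families remain in this region.

For given $y$, the number $\Phi''(2^ky)$ is $0$ or $1$ for all but at most one $k$. Since $a_k\to0$, our choice of sign gives, for $K$ large,
\begin{equation}\label{zinit}
R_-(0,\cdot)=0,\qquad z_+(0,\cdot)\le\tfrac14,\qquad z_+(0,0)\le-cA,\qquad z_+(0,y)=0\ \text{ for }y\ge2^{-K}.
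\end{equation}

\begin{proposition}\label{plane}
For $K$ and $A$ large, we have $T\le C/A$, and
\[
|\tilde U|\le C(2^{-K}+t),\qquad z_+\le1,\qquad|z_-|\le1 .
\]
There is $y_0\in[0,2^{-K}]$ such that
\begin{equation}\label{rate}
|z_+(t,\phi(t,y_0))|\ge c/(T-t)\qquad(0\le t<T).
\end{equation}
In the variational case, let $I_t=(\phi(t,y_0),\phi(t,y_0+T-t))$. Then $|I_t|\le C_*(T-t)^2$, and $\int_{I_t}|z_+|^{2+\eta}dx_1\to\infty$ as $t\to T$, for every $\eta>0$.
\end{proposition}

\begin{proof}
Let $T_0$ be a small constant and $t<\min(T,T_0)$. As a bootstrap hypothesis, assume that the state lies in the cube, that $z_+\le1$ and that $|z_-|\le1$. Integrating \eqref{riem} and $\p_+u=p_0+c_+p_1$ gives $|\tilde U|\le C(2^{-K}+t)$. Differentiating \eqref{riem} gives
\begin{equation}\label{ricc}
\p_+z_+=-\gamma z_+^2+O(1+|z_+|),\qquad\p_-z_-=O(1+|z_+|).
\end{equation}
Thus $\p_+z_+\le C$, and so $z_+\le\frac14+Ct$. Next, $|z_+|\le2-z_+$ and $(c_+-c_-)z_+=G_+-\p_-R_+$. Along an integral curve of $\p_-$ we therefore have $\int|z_+|\,dt\le C(2^{-K}+t)$, whence $|z_-|\le C(2^{-K}+t)$. This closes the bootstrap.

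By \eqref{gamma} and \eqref{ricc}, there is $C_1$ such that
\begin{equation}\label{inv}
c\le\p_+(1/z_+)\le C\qquad\text{wherever }z_+\le-C_1 .
\end{equation}
On the curve $y=0$, this and \eqref{zinit} give $T\le C/A<T_0$. By maximality, there are $t_n\to T$ and $y_n\ge0$ with $z_+(t_n,\phi(t_n,y_n))\to-\infty$. For $y\ge2^{-K}$, \eqref{zinit} and \eqref{ricc} keep $|z_+|\le1$. So we may assume that $y_n\to y_0\in[0,2^{-K}]$. Integrating \eqref{inv} backward, which is possible down to $t=0$ because $T$ is small, we find
\[
|z_+(t,\phi(t,y_n))|^{-1}\le o(1)+C(t_n-t).
\]
In the limit this is \eqref{rate}.

In the variational case, $R_-=0$ and $R_+$ is constant along the curves $\phi$. These are therefore straight lines, $\phi$ is smooth up to $t=T$, and $z_+(t,\phi)=z_+(0,y)/\phi_y$. By \eqref{rate}, $z_+(0,y_0)\ne0$ and $\phi_y(T,y_0)=0$. Hence $0<\phi_y\le C_*(T-t)$ for $y_0\le y\le y_0+T-t$. This bounds $|I_t|$, and the change of variable $x_1=\phi(t,y)$ gives $\int_{I_t}|z_+|^{2+\eta}dx_1\ge c_*(T-t)^{-\eta}$ for $t$ near $T$.
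\end{proof}

\section{The domain of dependence near the singularity}

We now show that the singularity of $\tilde u$ is forced on the two-dimensional problem. Let $V(U)$ be the rightmost point of the ellipse $E(U)$, so that $V_1=c_+$. For $|b|\le2^{-K'/2}$, define the curve
\[
Z(t)=(y_0,b)+\int_0^tV\big(\tilde U(t',\phi(t',y_0))\big)\,dt' .
\]
Its first component is $\phi(t,y_0)$.

\begin{lemma}\label{ellipse}
There is a constant $\varrho_0$ such that, if $d=x_1-\phi(t,y_0)\ge0$, then every $V'\in E(\tilde U(t,x_1))$ and every unit vector $\n$ satisfy
\[
V'\cdot\n\ge\dot Z(t)\cdot\n-\varrho_0(1+\n_1)-Cd .
\]
\end{lemma}

\begin{proof}
Let $U^0=(u^0,R_+^0,R_-^0)$ be the state at $(t,\phi(t,y_0))$. By Proposition \ref{plane}, $\tilde U(t,x_1)$ is within $Cd$ of a state $U'=(u^0,R_+',R_-^0)$ with $R_+'\le R_+^0$. So $V'$ is within $Cd$ of some $V''\in E(U')$. The curvature of the ellipse and \eqref{gamma} give, respectively,
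\[
|V''-V(U')|^2\le C\big(c_+(U')-V_1''\big),\qquad|V(U')-V(U^0)|^2\le C\big(c_+(U^0)-c_+(U')\big).
\]
Hence $|V''-\dot Z|^2\le2\varrho_0(\dot Z_1-V_1'')$ for a constant $\varrho_0$. This says that $V''$ lies in the disc of centre $\dot Z-\varrho_0e_1$ and radius $\varrho_0$.
\end{proof}

\begin{proposition}\label{nosol}
Let $B'$ be a disc centred at $0$, and let $K$ and $A$ be large. The data \eqref{data} have no strong solution on $[0,T]\times B'$, where $T\le C/A$ is the time in Proposition \ref{plane}. If the equation is variational, they have no solution there.
\end{proposition}

\begin{proof}
Suppose that $u$ is such a solution. Let $\mathcal D_t$ be the open disc with leftmost point $Z(t)$ and radius $\varrho(t)=(\varrho_0+1)(T-t)$. We claim that $u=\tilde u$ in $\mathcal D_t$ for $t<T$.

On $\mathcal D_0$ we have $(x_2-b)^2\le2\varrho(0)(x_1-y_0)\le x_1$. So $\mathcal D_0\subset\Pi$, and $W=u-\tilde u$ has zero data there. Fix $0<\alpha\le1/2$ and consider the discs $\mathcal D_t^\alpha=\mathcal D_t+\alpha te_1$, which lie in $B'$. At the boundary point with outer normal $\n$, we have $d=\alpha t+\varrho(1+\n_1)$, and the normal velocity of the boundary is
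\[
v_\n=\dot Z\cdot\n-(\varrho_0+1)(1+\n_1)+\alpha\n_1 .
\]
As $T$ is small, Lemma \ref{ellipse} gives, for all $V'\in E(\tilde U)$,
\begin{equation}\label{space}
V'\cdot\n-v_\n\ge(1+\n_1)(1-\alpha-C\varrho)+\alpha(1-Ct)\ge\alpha/2 .
\end{equation}

We work on $[0,T']$ with $T'<T$, where $\tilde u$ is smooth, and evaluate $g$ and $\T$ at $\tilde U$. Set
\[
J^i=(\T W)g^{ij}\p_jW-\tfrac12\T^ig^{jk}\p_jW\p_kW+\T^iW^2 .
\]
Then $J^0\approx|\p W|^2+W^2$ and $(J^1,J^2)\in J^0E(\tilde U)$. By \eqref{space}, the outgoing flux $J^a\n_a-v_\n J^0$ is at least $\alpha J^0/2$. Subtracting the two equations gives $|\Box_gW|\le C_*(1+|\p^2u|)(|W|+|\p W|)$, so that $|\p_iJ^i|\le C_*(1+|\p^2u|)J^0$. If $u$ is strong, Gronwall's lemma gives $W=0$ in $\mathcal D^\alpha_t$.

In the variational case, let $\mathscr R(t,x,z)=\mathscr L(\p\tilde u+z)-\mathscr L(\p\tilde u)-\mathscr L_p(\p\tilde u)\cdot z$. At $z=\p W$ we have $\p_i(\mathscr R_{z_i})=0$. We use instead the current
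\[
\tilde J^i=(\T W)\mathscr R_{z_i}-\T^i\mathscr R+\mathscr L_{p_0p_0}(\p\tilde u)\T^iW^2=\mathscr L_{p_0p_0}(\p\tilde u)J^i+O(|\p W|^3).
\]
Since $\p W$ is continuous and belongs to $H^1$, the chain rule applies. The second derivatives of $W$ cancel in $\p_i\tilde J^i$, and $\p_{t,x}\mathscr R=O(|z|^2)$. Hence $|\p_i\tilde J^i|\le C_*J^0$. Suppose that $W$ and $\p W$ vanish in the discs up to time $t_0<T'$. By uniform continuity, $\p W$ is small in them for a little longer. During that time $\tilde J^0\approx J^0$ and the outgoing flux is nonnegative, so $W=0$ by Gronwall's lemma. Thus $W=0$ in $\mathcal D_t^\alpha$ in this case too. Letting $\alpha\to0$ proves the claim.

Now $|z_+|\le C(1+|\p^2\tilde u|)$. So \eqref{rate} gives $\|\p^2u(t)\|_{L^\infty(B')}\ge c/(T-t)-C$, which is impossible for a strong solution. In the variational case, $I_t\times\{Z_2(t)\}\subset\mathcal D_t$ for $t$ near $T$. As $b$ varies, these segments fill a rectangle of fixed height. By Proposition \ref{plane}, $\|\p^2u(t)\|_{L^{2+\eta}(B')}\to\infty$ for every $\eta>0$, which is impossible for a solution.
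\end{proof}

\section{A category argument to obtain instantaneous blow-up}\label{sbaire}

\begin{proof}[Proof of Theorem \ref{neg}]
Let $\mathcal S_n\subset\X(B)$ be the set of data that have a solution on $[0,1/n]\times B$ with
\[
\sup_t\|(u,\p_tu)\|_{H^{2+1/n}(B)\times H^{1+1/n}(B)}\le n .
\]
For the assertion on strong solutions, we also require $\|\p^2u\|_{L^1L^\infty}\le n$. The set in the theorem is $\bigcup_n\mathcal S_n$.

Each $\mathcal S_n$ is closed. Indeed, along a convergent sequence of data, the equation bounds $\p_t^2u$ in $L^\infty L^2$. By the theorems of Rellich and Ascoli, a subsequence of the solutions converges in $C(H^s\times H^{s-1})$ for $2<s<2+1/n$. The limit is a solution, and it obeys the same bounds by lower semicontinuity and Fatou's lemma.

Each $\mathcal S_n$ has empty interior. Given data in $C_c^\infty(B)^2$, choose a disc $B'\subset B$ that misses their support. Add a translate of \eqref{data} supported in $B'$, with $K$ large and $C/A\le1/n$. The perturbation is arbitrarily small by Lemma \ref{small}, and the sum is not in $\mathcal S_n$ by Proposition \ref{nosol}.
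\end{proof}

\section{Control of the light cones}\label{scones}

We turn to Theorem \ref{pos}. In this section and the next, $g$ is a smooth metric on $[0,T]\times\R^2$ with bounded derivatives. We assume that $g^{00}=1$, $|g^{ij}|\le\Lambda$, $(\bar g^{ab})\ge\Lambda^{-1}$, and
\begin{equation}\label{hyp}
|\p g|\le\kappa(t),\qquad|\Box_gg^{ij}|\le\kappa(t)^2,\qquad T\int_0^T\kappa^2\,dt\le\epsilon^2 .
\end{equation}
Constants depend only on $\Lambda$, and $\epsilon$ is small in terms of $\Lambda$. With $\mathcal M$ the uncentred Hardy--Littlewood maximal function, put
\[
\tilde\kappa=\kappa+\mathcal M\kappa+\|\kappa\|_{L^2}^2,\qquad\text{so that }\int_0^T\tilde\kappa\,dt\lesssim\epsilon .
\]

At a point $P=(s,y)$, the $\bar g$-unit vectors are $N(P,\theta)=(\bar g^{ab}(P))^{1/2}n(\theta)$. Let $t\mapsto(t,X_P(t,\omega))$ be the null geodesic through $P$ tangent to $\T+N(P,\omega)$. Dots denote derivatives in $t$ along it. Its tangent is $L=\T+N$, where $N=N(\cdot,\theta)$ for some angle $\theta(t,\omega)$. Let $e=N(\cdot,\theta+\pi/2)$, and let $\nu L$ be the affinely parametrised tangent with $\nu(s)=1$. The geodesic equation gives
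\begin{equation}\label{geo}
|\dot L|+|\dot\theta|+|\dot e|+|\dot\nu/\nu|\lesssim\kappa .
\end{equation}
In particular, $\theta=\omega+O(\epsilon)$ and $\nu=1+O(\epsilon)$. For any variation $\delta X$ through null geodesics, the Gauss lemma says that
\begin{equation}\label{gauss}
\nu\,\bar g(\delta X,N)\ \text{ is independent of }t .
\end{equation}
Hence $\p_\omega X_P=\rho e$, where $\rho(s)=0$ and $\dot\rho(s)=1$.

\begin{lemma}\label{jacobi}
With $\tau=t-s\ne0$, we have
\[
|\rho/\tau-1|\lesssim\min(\epsilon,|\tau|\tilde\kappa(t)),\qquad|\p_t(\rho/\tau)|+|\dot\rho/\rho-1/\tau|\lesssim\tilde\kappa(t).
\]
\end{lemma}

\begin{proof}
The space $L^\perp/L$ has dimension one, so the curvature operator on it equals its trace. The Jacobi equation is thus
\[
\ddot\rho+(\dot\nu/\nu)\dot\rho=-R_{ij}L^iL^j\rho .
\]
With $\Gamma_j=g_{jk}g^{lm}\Gamma^k_{lm}$, the Ricci tensor is
\[
R_{ij}=-\tfrac12\Box_gg_{ij}+\tfrac12(\p_i\Gamma_j+\p_j\Gamma_i)+O(|\p g|^2).
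\]
By \eqref{hyp} and \eqref{geo}, $R_{ij}L^iL^j=\dot b+O(\kappa^2)$, where $b=\Gamma_jL^j=O(\kappa)$. Therefore $\sigma=\dot\rho+b\rho$ satisfies
\[
\dot\rho=\sigma+O(\kappa)\rho,\qquad\dot\sigma=O(\kappa)\sigma+O(\kappa^2)\rho,\qquad\sigma(s)=1 .
\]
Gronwall's lemma bounds $|\sigma|+|\rho|/T$, and then gives $|\rho|\lesssim|\tau|$. Let
\[
\eta=\Big|\int_s^t\kappa\Big|+|\tau|\Big|\int_s^t\kappa^2\Big|\lesssim\min(\epsilon,|\tau|\tilde\kappa(t)).
\]
Integrating the system again, we obtain $|\sigma-1|\lesssim\eta$, then $|\rho-\tau|\lesssim|\tau|\eta$, and $|\dot\rho-1|\lesssim\eta+|\tau|\kappa$. The lemma follows.
\end{proof}

Given a point $P_0$, the change of variables $x\mapsto(\bar g^{ab}(P_0))^{-1/2}(x-tg^{0\cdot}(P_0))$ turns $g(P_0)$ into the Minkowski metric and distorts spatial lengths by a bounded factor. We call these \emph{normal coordinates} at $P_0$. Two points at distance $O(T)$ can be joined by three segments of bounded speed, so the values of $g$ at them differ by $O(\int\kappa)=O(\epsilon)$. In normal coordinates, for $P$ within $O(T)$ of $P_0$, we therefore have
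\begin{equation}\label{flat}
\dot X_P=n(\omega)+O(\epsilon),\qquad\p_\omega X_P=(t-s)\big(n(\omega+\pi/2)+O(\epsilon)\big).
\end{equation}

\begin{lemma}\label{overlap}
Let $P=(s,y)$, $P'=(s',y')$ and $t<s'<s$. Put $r=s-t$, $r'=s'-t$ and $d=s-s'$. For every arc $I$ of length at most $1/5$ and every $\delta>0$,
\[
\big|\{(\omega,\omega')\in I^2:\ |X_P(t,\omega)-X_{P'}(t,\omega')|\le\delta\}\big|\lesssim\delta^{3/2}(rr'd)^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{flat}, a ball of radius $\delta$ contains $X_P(t,\omega)$ only for a set of $\omega\in I$ of measure $O(\delta/r)$, and similarly for $P'$ with $O(\delta/r')$. If $\delta\gtrsim r'$, the set in the lemma thus has measure $O(\delta/r)$, which suffices because $d\le r$.

Assume now that $\delta\ll r'$. We may suppose that $|y-y'|\lesssim T$, as the set is otherwise empty. It remains to show that the admissible $\omega$ have measure $O(\sqrt{\delta r'/(rd)})$. We use normal coordinates at $P'$, rotated so that $I\subset[-\frac1{10},\frac1{10}]$.

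Let $\Omega$ be the convex set $\{|x-y'|\le CT,\ |x_2-y_2'|<r'/2\}$, with $C$ so large that the ball contains both fronts at time $t$. For $x\in\Omega$ and $|\theta|\le1$, put $Y(x,\theta)=X_{(t,x)}(s',\theta)$. By \eqref{flat},
\begin{equation}\label{Y}
Y=x+r'(n(\theta)+O(\epsilon)),\qquad r'/2\le\p_\theta Y_2\le2r' .
\end{equation}
So there is a unique, smooth $\theta'(x)\in(-1,1)$ with $Y_2(x,\theta'(x))=y_2'$. Define $\Psi(x)=Y_1(x,\theta'(x))$. Apply \eqref{gauss} to this family of geodesics, between the times $t$ and $s'$. At time $s'$ the variation is parallel to $e_1$, and $\bar g(e_1,N)\approx1$. We obtain
\begin{equation}\label{dPsi}
d\Psi=c(x)\,\bar g\big(N((t,x),\theta'(x)),\cdot\,\big),\qquad c(x)\approx1 .
\end{equation}
For $\omega'\in I$, the point $x=X_{P'}(t,\omega')$ satisfies $|x_2-y_2'|<r'/4$. The geodesic joining it to $P'$ is the one with angle $\theta'(x)$, so $\Psi(x)=y_1'$. Hence every admissible $\omega$ lies in $I_0=\{\omega\in I:X_P(t,\omega)\in\Omega\}$ and satisfies
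\[
|\chi(\omega)-y_1'|\lesssim\delta,\qquad\text{where }\chi(\omega)=\Psi(X_P(t,\omega)).
\]
By \eqref{flat}, $I_0$ is an interval.

For $\omega\in I_0$, let $x=X_P(t,\omega)$, $\theta=\theta(t,\omega)$ and $\theta'=\theta'(x)$. Then $Y(x,\theta)=X_P(s',\omega)$. Set $k(\omega)=X_{P,2}(s',\omega)-y_2'$. From \eqref{Y} and \eqref{dPsi}, we get
\[
k(\omega)=c_1r'(\theta-\theta'),\qquad\chi'(\omega)=-c\rho\sin(\theta-\theta'),
\]
where $c_1\approx1$, $-\rho\approx r$ and $|\theta-\theta'|\le5/4$. Thus $\chi'=c_2(r/r')k$ with $c_2\approx1$.

By \eqref{flat}, $-k'\approx d$. For $a>0$, the set $\{|k|\le ad\}$ is therefore an interval of length $O(a)$. Its complement in $I_0$ consists of at most two intervals, on which $\chi$ is monotone with $|\chi'|\gtrsim rad/r'$. So the admissible $\omega$ have measure $O(a+\delta r'/(rad))$. Take $a=\sqrt{\delta r'/(rd)}$.
\end{proof}

\section{A Strichartz estimate without loss}

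\begin{theorem}\label{str}
Assume \eqref{hyp}. Let $\varphi\in C^\infty([0,T];H^\infty)$ have spatial Fourier support in $\lambda/2\le|\xi|\le2\lambda$. Then
\[
\|\p\varphi\|_{L^4L^\infty}\lesssim\lambda^{3/4}\mathcal N,\qquad\mathcal N=\|\p\varphi\|_{L^\infty L^2}+\|\Box_g\varphi\|_{L^1L^2}.
\]
\end{theorem}

\begin{proof}
If $T\le1/\lambda$, this is Bernstein's inequality. Assume that $T>1/\lambda$.

\emph{Preliminary work.} Let $\Theta(x)=\lambda^2(1+\lambda|x|)^{-3}$. A function with frequencies $O(\lambda)$ is pointwise bounded by a constant times the convolution of its modulus with $\Theta$. Let $g_\lambda$ be $g$ smoothed in space at frequency $\lambda$, so that $|g-g_\lambda|\lesssim\kappa/\lambda$ and $g_\lambda^{00}=1$. With $\Xi=|\Box_{g_\lambda}\varphi|+\tilde\kappa|\p\varphi|$, we get
\begin{equation}\label{maj}
|\Box_g\varphi|+\tilde\kappa|\p\varphi|\lesssim\Theta*\Xi,\qquad\|\Xi\|_{L^1L^2}\lesssim\mathcal N .
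\end{equation}
We first prove that
\begin{equation}\label{goal}
\|\varphi\|_{L^4L^\infty}\lesssim\lambda^{-1/4}\mathcal N .
\end{equation}
On $[0,1/\lambda]$ this is again Bernstein's inequality. A cutoff in time at scale $1/\lambda$ changes $\mathcal N$ by at most a bounded factor. So for \eqref{goal} we may assume that $\varphi$ vanishes near $t=0$, and we extend it by $0$ to $t<0$. For $P=(s,y)$, define
\[
\mathcal I\varphi(P)=\int_0^\infty\int_0^{2\pi}\Big(\varphi(P)-\varphi\big(s-r,X_P(s-r,\omega)\big)\Big)\,d\omega\,\frac{dr}{r^{3/2}},
\]
where the second term is $0$ for $r>s$. Put $G(s)=\|\mathcal I\varphi(s)\|_\infty$ and $S(s)=\|\varphi(s)\|_\infty$.

\emph{Step 1: integration on a cone.} On the past cone of $P$, use the coordinates $(t,\omega)$, and put $r=s-t$ and $\underline L=\T-N$. The derivative along $e$ is $\p_e=\rho^{-1}\p_\omega$. We compute $\p_e\dot X_P$ in two ways:
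\[
(\p_e\theta)e+O(\kappa)=\p_e\dot X_P=\rho^{-1}\p_t(\rho e)=(\dot\rho/\rho)e+O(\kappa).
\]
By Lemma \ref{jacobi}, it follows that $\p_ee=-(\p_e\theta)N+O(\kappa)=N/r+O(\tilde\kappa)$. Since $\Box_g=(L^i\underline L^j-e^ie^j)\p_i\p_j$ and $N=\frac12(L-\underline L)$, we obtain
\[
\Box_g\varphi=\p_t(\underline L\varphi)-\rho^{-1}\p_\omega(e\varphi)+\frac{L\varphi-\underline L\varphi}{2r}+O(\tilde\kappa|\p\varphi|).
\]
Multiply by $\mu=-\rho/r$ and integrate in $\omega$. The angular term drops out. By Lemma \ref{jacobi}, $|\dot\mu|+|\mu-1|/r\lesssim\tilde\kappa$. With $m=\int\varphi\,d\omega$ and $Q=\int\mu\,\underline L\varphi\,d\omega$, the bound \eqref{maj} gives
\[
\Big|\dot Q-\frac Q{2r}+\frac{\dot m}{2r}\Big|\lesssim\int\Theta*\Xi\,d\omega .
\]
After multiplication by $r^{1/2}$, the first two terms form $\p_t(r^{1/2}Q)$, whose integral over $[0,s]$ is zero. An integration by parts gives $\int_0^sr^{-1/2}\dot m\,dt=\frac12\mathcal I\varphi(P)$. Hence
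\begin{equation}\label{cone}
|\mathcal I\varphi(P)|\lesssim\int_0^s(s-t)^{1/2}\int_0^{2\pi}(\Theta*\Xi(t))(X_P(t,\omega))\,d\omega\,dt .
\end{equation}

\emph{Step 2: a maximal estimate.} Fix $t$, an arc $I$ of length at most $1/5$, and a measurable function $y(s)$. For $\psi\in L^2(\R^2)$ and $t<s\le T$, set
\[
\mathcal A\psi(s)=(s-t)^{1/2}\int_I(\Theta*\psi)\big(X_{(s,y(s))}(t,\omega)\big)\,d\omega .
\]
We have $\Theta*\Theta\lesssim\Theta$. Apply Lemma \ref{overlap} with $\delta=2^k/\lambda$, $k\ge0$. The kernel of $\mathcal A\mathcal A^*$ is then at most a constant times
\[
(rr')^{1/2}\sum_{k\ge0}\lambda^22^{-3k}(2^k/\lambda)^{3/2}(rr'|s-s'|)^{-1/2}\lesssim\lambda^{1/2}|s-s'|^{-1/2}.
\]
By the Hardy--Littlewood--Sobolev inequality, $\|\mathcal A\|_{L^2\to L^4}\lesssim\lambda^{1/4}$, uniformly in $y(\cdot)$. Cover the circle by finitely many arcs, and use Minkowski's inequality in \eqref{cone}. We get
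\begin{equation}\label{G}
\|G\|_{L^4}\lesssim\lambda^{1/4}\|\Xi\|_{L^1L^2}\lesssim\lambda^{1/4}\mathcal N .
\end{equation}

\emph{Step 3: inversion of $\mathcal I$.} Let $\mathcal I_0$ be the operator $\mathcal I$ for the Minkowski metric. It is the space-time Fourier multiplier
\[
\ell(\zeta)=\int_0^\infty\int_0^{2\pi}\big(1-e^{-ir\zeta\cdot(1,n(\omega))}\big)\,d\omega\,\frac{dr}{r^{3/2}} .
\]
This function is continuous and homogeneous of degree $1/2$, and $\operatorname{Re}\ell>0$ away from $0$. For $a>0$, the function $e^{-a\ell}$ is the Fourier transform of a probability measure $p_a$ carried by $\{|x|\le t\}$. Indeed, restricting the integral to $r>r_0$ gives a compound Poisson law, and we let $r_0\to0$. As $e^{-a\ell}$ is integrable, $p_a$ has a density, and $p_a=a^{-6}p_1(\cdot/a^2)$.

Fix $P_0=(s_0,y_0)$ and use normal coordinates there. The spatial frequencies of $\varphi$ remain comparable to $\lambda$. The identity $1=e^{-a\ell}+\int_0^a\ell e^{-b\ell}\,db$ gives
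\begin{equation}\label{semi}
\varphi(P_0)=p_a*\varphi(P_0)+\int_0^ap_b*\mathcal I_0\varphi(P_0)\,db .
\end{equation}
Only values in the flat past cone of $P_0$ occur, so it does not matter how $\varphi$ is extended beyond $T$.

Let $\vartheta$ be a Schwartz function on $\R^2$ with integral $1$, and write $\vartheta_\lambda=\lambda^2\vartheta(\lambda\,\cdot)$. If the Fourier support of $\vartheta$ is small enough, then $\vartheta_\lambda*_x\varphi=0$. So we may replace $p_a$ by $p_a-\vartheta_\lambda*_xp_a$ in the first term of \eqref{semi}. Take $a=C_2\lambda^{-1/2}$, with $C_2$ so large that
\[
\|p_a-\vartheta_\lambda*_xp_a\|_{L^1(\R^3)}=\|p_1-\vartheta_{C_2^2}*_xp_1\|_{L^1(\R^3)}\le\tfrac14 .
\]
At a point $P=(s,y)$ of the flat past cone of $P_0$, \eqref{flat} shows that the true and the flat geodesics are within $O(\epsilon r)$ of each other at time $s-r\ge0$. By Bernstein's inequality,
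\[
|\mathcal I\varphi(P)-\mathcal I_0\varphi(P)|\le(k_1*S)(s),\qquad k_1(r)=C\min(\epsilon\lambda r,1)r^{-3/2}\mathbf 1_{r>0},
\]
and $\|k_1\|_{L^1}\lesssim(\epsilon\lambda)^{1/2}$. Put
\[
k_0(t)=\|(p_a-\vartheta_\lambda*_xp_a)(t)\|_1,\qquad k_2(t)=\int_0^a\|p_b(t)\|_1\,db .
\]
These kernels do not depend on $P_0$, and $\|k_0\|_{L^1}\le\frac14$, $\|k_2\|_{L^1}=a$. Taking the supremum over $y_0$ in \eqref{semi}, we find
\[
S\le k_0*S+k_2*(G+k_1*S).
\]
For $\epsilon$ small, Young's inequality gives $\|S\|_{L^4}\le\frac12\|S\|_{L^4}+a\|G\|_{L^4}$. Together with \eqref{G}, this proves \eqref{goal}.

\emph{Step 4: derivatives.} We return to the original $\varphi$. By \eqref{goal} and Bernstein's inequality, only $\p_t\varphi$ remains. Let $0<\delta<1$, and let $I\subset[0,T]$ be an interval of length $\delta/\lambda$ containing $s$. Then
\[
\|\p_t\varphi(s)\|_\infty\lesssim(\lambda/\delta)^2\int_I\|\varphi\|_\infty\,dt+\int_I\|\p_t^2\varphi\|_\infty\,dt .
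\]
By \eqref{maj}, $\|\p_t^2\varphi\|_\infty\lesssim\lambda\|\p\varphi\|_\infty+\lambda\|\Xi\|_2$. Young's inequality now gives
\[
\|\p_t\varphi\|_{L^4L^\infty}\lesssim\delta^{-1}\lambda\|\varphi\|_{L^4L^\infty}+\delta\|\p\varphi\|_{L^4L^\infty}+\lambda^{3/4}\mathcal N .
\]
For $\delta$ small, the middle term is absorbed.
\end{proof}

\section{Well-posedness at the endpoint}\label{swp}

\begin{proof}[Proof of Theorem \ref{pos}]
\emph{A priori bounds.} Consider first data in $H^\infty$ with $\X_*$ norm at most $M$. They have a smooth solution, which can be continued as long as its Sobolev norms stay bounded \cite{HKM}. Differentiating \eqref{QLW} gives
\begin{equation}\label{sys}
\Box_{g(U)}U=Q_0(U)+Q_1(U)\p U+Q_2(U)(\p U,\p U),\qquad Q_0(0)=0,
\end{equation}
with smooth coefficients. Put $\mathcal E^s(t)=\|U\|_{B^{s+1}_{w,q}}+\|\p_tU\|_{B^s_{w,q}}$, and let $\mathcal E_*$ be this quantity for $s=3/4$, $w=1$, $q=1$. Computing $\p_t^2u(0)$ from the equation and using Lemma \ref{calc}, we get
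\[
\mathcal E_*(0)\le M_1=M_1(M),\qquad\mathcal E^{3/4}(0)\le C(M,w)\|(f,h)\|_{\X_{w,q}} .
\]

Assume that on $[0,T]$, with $T\le1$ and $T^{3/4}R\le1$, we have
\begin{equation}\label{boot}
\sup_t\mathcal E_*+\|\p U\|_{L^4L^\infty}\le R .
\end{equation}
Then $\|U\|_\infty\le CM_1+1$, so the constant $\Lambda$ for $g(U)$ depends only on $M$. By \eqref{sys} and the chain rule, \eqref{hyp} holds with $\kappa=C(M)(1+\|\p U\|_\infty)$, provided that $T$ is small in terms of $M$ and $R$.

Since $g^{00}=1$, the function $\Box_gP_kU-P_k\Box_gU$ is a sum of commutators $[a,P_k]\nabla b$, with $a=g^{ij}(U)-g^{ij}(0)$ and $b$ a component of $\p U$. We estimate these by Lemma \ref{calc}. In the right side of \eqref{sys}, we first bound $Q_l(U)\p U$ in $B^s_{w,q}$ by $C(R)\mathcal E^s$, using the product estimate with $\|\p U\|_2$. We then multiply by the remaining factor $\p U$, using the product estimate with $L^\infty$ norms. For all $s\ge3/4$, this yields
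\begin{equation}\label{source}
\big\|(w_k2^{ks}\|\Box_gP_kU\|_2)_k\big\|_{\ell^q}\le C(M,R,s,w)\,\kappa\,\mathcal E^s .
\end{equation}
As $\int\kappa\le1$, the standard energy inequality for $e_k=\|\p P_kU\|_2+\|P_kU\|_2$ reads
\begin{equation}\label{energy}
e_k(t)\le C(M)\Big(e_k(0)+\int_0^t\|\Box_gP_kU\|_2\,dt'\Big).
\end{equation}
Apply Theorem \ref{str} to $P_kU$ for $k\ge1$, apply Bernstein's inequality to $P_0U$, and sum over $k$. By \eqref{source} and \eqref{energy},
\[
\sup_t\mathcal E_*+\|\p U\|_{L^4L^\infty}\le C_0(M)\Big(M_1+C(M,R)R\int_0^T\kappa\,dt\Big).
\]
Choose $R=4C_0M_1$, and then $T=T(M)$ so small that the right side is at most $R/2$. By continuity, \eqref{boot} holds on $[0,T]$ as long as the solution exists. Then \eqref{source}, \eqref{energy} and Gronwall's lemma give
\begin{equation}\label{pers}
\mathcal E^s(t)\le C(M,s,w)\,\mathcal E^s(0)
\end{equation}
for all $s\ge3/4$ and all $w$, $q$. In particular, the smooth solution exists on the whole of $[0,T]$.

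\emph{Uniqueness.} The difference $W$ of two strong solutions $u$, $u'$ satisfies
\[
|\Box_{g(U)}W|\lesssim(1+|\p^2u'|)(|W|+|\p W|).
\]
The energy inequality bounds $(W,\p_tW)$ in $C([0,T];H^1\times L^2)$ by its initial value. The constant depends only on the $L^\infty$ norms of $U,U'$ and the $L^1L^\infty$ norms of $\p U,\p U'$.

\emph{Existence and continuity.} Take a sequence of data that converges in $\X_{w,q}$ and is bounded in $\X_*$. These data and their regularisations by $P_{\le n}$ have uniformly small tails. They are therefore bounded in $\X_{ww',q}$ for some weight $w'$ that tends to infinity.

By \eqref{pers}, the smooth solutions issued from the regularised data are bounded in $L^\infty([0,T];\X_{ww',q})$, so their high frequencies are uniformly small in $\X_{w,q}$. The estimate on differences controls their low frequencies. For fixed data, they thus converge in $C([0,T];\X_{w,q})$ as $n\to\infty$. The limit solves \eqref{QLW} and inherits \eqref{boot} and the bound in $\X_{ww',q}$. The same splitting of frequencies, applied to the limits, proves continuous dependence.
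\end{proof}

\begin{remark}
The a priori bounds use only the form \eqref{sys}. So for the equations $g^{ij}(u)\p_i\p_ju=q^{ij}(u)\p_iu\p_ju$ of \cite{ST}, the lifespan of smooth solutions is bounded below in terms of the norm of the data in $B^{7/4}_{2,1}\times B^{3/4}_{2,1}$. We do not claim uniqueness of rough solutions for that form.
\end{remark}

\end{document}
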